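\documentclass[11pt,reqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\P{\mathbb P}\def\E{\mathbb E}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\H{\mathbb H}\def\G{\mathbb G}\def\B{\mathbb B}
\def\K{\mathcal K}\def\F{\mathcal F}\def\Ck{\mathsf C}\def\hh{\mathfrak h}
\def\eps{\varepsilon}\def\1{\mathbf 1}\def\CLE{\mathrm{CLE}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Near-critical free boundary dimers:\\ from Dirichlet to Neumann, and from $\CLE_4$ to the arc loop ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find all the scaling limits of the free boundary dimer model in the half-plane when the monomer weight $z$ may depend on the mesh $\delta$. They are indexed by $m=\lim 2\min(z^2,z^{-2})/\delta\in[0,\infty]$. The height function converges to the Dirichlet Gaussian free field if $m=0$, to the Neumann one if $m=\infty$, and to a field without scale invariance in between. For two independent copies we prove that all arcs and loops converge as curves. When $0<m<\infty$ the limit is a new object: a two-valued determinantal process on the real line serves as boundary data for a free field, and the curves are the level lines of that field. These ensembles form a continuous path from nested $\CLE_4$ to the arc loop ensemble. The endpoint $m=\infty$ contains a conjecture of Berestycki, Lis and Qian.
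\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Free boundary dimers}

Let $\G=\Z\times\Z_{\ge0}\subset\mathbb C$, with nearest neighbour edges. Put $s(x,y)=(-1)^{x+y}$, and call a vertex black if $s=1$ and white otherwise. A configuration of the \textbf{free boundary dimer model} is a matching $M$ of $\G$ covering every vertex off the real line. Uncovered vertices are \textbf{monomers}, and each has weight $z>0$. We write $\mu_z$ for the infinite volume measure constructed by Berestycki, Lis and Qian \cite{BLQ}.

The \textbf{height function} $h$ is defined on faces, up to a constant. We add a boundary face under each edge of the real line, and regard a monomer at $(x,0)$ as a dimer from $(x,-1)$ to $(x,0)$. Let $s(e)$ be the value of $s$ at the lower or left endpoint of $e$. Then $h$ increases by $s(e)(\1_{e\in M}-\mu_z(e\in M))$ when a vertical edge $e$ is crossed to the right. It decreases by this amount when a horizontal edge is crossed upwards.

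If $M_1,M_2$ are independent samples, $M_1\triangle M_2$ consists of \textbf{loops} and of \textbf{arcs} joining monomers. We call both \textbf{strands}. The function $H=h_1-h_2$ jumps by $\pm1$ across each strand. Exchanging the two matchings along a strand reverses its jump and preserves the weight.

It was shown in \cite{BLQ} that, for fixed $z>0$, the height function converges to the Neumann Gaussian free field (GFF). The authors conjectured that the arcs converge to the arc loop ensemble (ALE) of \cite{ASW,QW}. They also pointed to a discontinuity: for $z=0$ and $z=\infty$ the limit is the Dirichlet field. We describe the whole passage between these behaviours, for both the field and the curves.

\subsection{Statement of main results}

We rescale $\G$ by $\delta\to0$ and let $z=z(\delta)\in(0,\infty)$ satisfy
\begin{equation}\label{m}
2\min(z^2,z^{-2})/\delta\longrightarrow m\in[0,\infty].
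\end{equation}
Any sequence of weights has such a subsequence. Let $\H$ be the open upper half-plane, with boundary $\partial\H=\R\cup\{\infty\}$. Let $G^{\rm Dir},G^{\rm Neu}=-\log|u-v|\pm\log|u-\bar v|$. A GFF always has covariance $\pi^{-2}$ times such a Green's function, so that the height gap $2\lambda$ of \cite{SS} equals $1$.

\begin{thm}[Height function]\label{T1}
Tested against smooth compactly supported functions $f$ of mean zero, $h$ converges in law to a field $\Phi_m$. This field is $1/\sqrt2$ times a Dirichlet GFF plus an independent harmonic function, and
\begin{equation}\label{var}
\var(\Phi_m,f)=\frac1{2\pi^2}\iint f(u)f(v)G^{\rm Dir}(u,v)+\frac1{\pi^2}\int_0^\infty\frac mq\log\Big(1+\frac qm\Big)\Big|\int f(u)e^{iqu}du\Big|^2\frac{dq}q .
\end{equation}
The fields $\sqrt2\,\Phi_0$ and $\sqrt2\,\Phi_\infty$ are the Dirichlet and the Neumann GFF.
\end{thm}

To describe the curves, recall that a random closed set $A$ is \textbf{local} for a GFF $\Gamma$ if, given a $\sigma$-field $\F_A$ containing $\sigma(A)$, the field is the sum of an $\F_A$-measurable distribution $\Gamma_A$ and a Dirichlet GFF off $A$ \cite{SS,ASW}. Off $A$, the distribution $\Gamma_A$ is a harmonic function $\hh_A$. The set is \textbf{thin} if $\Gamma_A=\hh_A$ as distributions. All our local sets contain the boundary of the domain and are connected. Put
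\[
g_m(t)=\frac1\pi\int_0^\infty\frac{\sin kt}{k+m}\,dk,\qquad g_\infty=0,
\]
and let $\mathcal P$ denote harmonic extension from $\R$ to $\H$.

\begin{thm}[The limiting ensembles]\label{T2}
Let $m\in[0,\infty]$.
\begin{enumerate}
\item There is a random $\chi_m\in L^\infty(\R)$ with $|\chi_m|\le\frac12$, unique in law, whose correlation functions are
\begin{equation}\label{kondo}
\E\big[\chi_m(x_1)\cdots\chi_m(x_n)\big]=\det\big[g_m(x_i-x_j)\big]_{i,j\le n}.
\end{equation}
It takes the values $\pm\frac12$ if $m<\infty$. Moreover $\chi_0$ is constant and $\chi_\infty=0$.
\item Let $\Gamma=\Gamma^0+\mathcal P\chi_m$, where $\Gamma^0$ is an independent Dirichlet GFF. Given $\chi_m$, there is a unique thin local set $A_m$ of $\Gamma$ whose harmonic function $\eta$ takes values in $\{\pm\frac12\}$. It is a function of $(\chi_m,\Gamma^0)$.
\item The components of $A_m\cap\H$ are simple curves with both ends on $\R$.
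\end{enumerate}
\end{thm}

Let $\mathcal A_m$ be this collection of curves. In each component of $\H\setminus A_m$ take the nested $\CLE_4$ of the Dirichlet GFF $\Gamma-\eta$, and let $\mathcal L_m$ be the collection of all these loops. Give the arcs independent fair signs $\sigma_\alpha$, and let $\1_\alpha$ be the indicator of the region under $\alpha$. Modulo constants, set
\[
\Lambda_m=\Gamma-\eta+\sum_{\alpha\in\mathcal A_m}\sigma_\alpha\1_\alpha .
\]
We use the spherical metric for curves. Collections of curves converge if, for each $r>0$, they can eventually be matched with the limit so that every curve of diameter above $r$ is matched, and matched curves are within uniform distance $r$ up to reparametrisation.

\begin{thm}[Scaling limit of the curves]\label{T3}
Under \eqref{m}, the arcs, the loops and the height function $H$ of two independent samples of $\mu_z$ converge jointly in law to $(\mathcal A_m,\mathcal L_m,\Lambda_m)$. The law of the limit is continuous in $m\in[0,\infty]$, and dilation by $\rho$ changes $m$ into $m/\rho$. The difference of two independent copies of $\Phi_m$ has the law of $\Lambda_m$.
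\end{thm}

For $m=0$ there are no arcs, and $\mathcal L_0$ is nested $\CLE_4$. For $m=\infty$ the arcs form the ALE, so the case of fixed $z$ is Conjecture~1.4 of \cite{BLQ}. For $0<m<\infty$, the ensemble looks like $\CLE_4$ at small scales and like the ALE with its $\CLE_4$ loops at large scales.

\subsection{Heuristics: monomers as a relevant perturbation}

When $z=0$, two boundary holes of opposite colours at distance $r$ cost a factor of order $1/r$. The expected number of such pairs at distance of order $1/\delta$, in a window of that size, is thus of order $z^2/\delta$. This explains \eqref{m} for small $z$. For large $z$ the first row is almost all monomers, and the second row plays the same role with weight $1/z$.

In physical terms, monomers form a Coulomb gas on the boundary, and $\Phi_m$ should be the boundary sine-Gordon field at its free fermion point \cite{GZ}. The process $\chi_m$ should be the impurity spin of the Kondo model at its solvable point \cite{AY}. We neither prove nor use these two identifications.

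\subsection{Relation to earlier work}

The model goes back to Giuliani, Jauslin and Lieb \cite{GJL}. Near-critical limits of dimers under perturbations in the bulk were studied in \cite{BHS,BMR}. Lis, Rey and Ryan \cite{LRR} computed statistics of arcs in folded dimer models and matched them with the ALE. They stressed the two ways of signing arcs, independent and alternating, which come from \cite{QW} and which we use throughout.

For double dimers without monomers, topological observables were shown to converge in \cite{K14,Dub,BC}. Convergence as curves was proved in the half-plane in a recent preprint of OpenAI \cite{OAI}, and then in the Aztec diamond by Li \cite{Li}. We use the theorem of \cite{OAI} as an input (Theorem~\ref{TOAI}). It says nothing about a free boundary, and most of our work takes place there.

\subsection{Outline of the paper and structure of proof}

In Section~\ref{S2} we show that two copies of the model, with their arcs signed alternately, form a single bipartite dimer model. Section~\ref{S3} finds the limit of its height function and of its boundary values. Section~\ref{S4} contains crossing estimates, uniform in $z$. In the bulk they come from a comparison with $z=0$, and at the boundary from a transfer matrix inequality. Section~\ref{S5} proves that the spatial Markov property survives in the limit. Section~\ref{S6} identifies the limiting curves through local sets, a strategy used for other models in \cite{SS,DLQ}.

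Constants $c,C$ never depend on $z$ or $\delta$.

\section{The doubled graph and its inverse Kasteleyn matrix}\label{S2}

\subsection{Dimer representation of two copies}

We start on the cylinder $V=(\Z/2n\Z)\times\{0,\dots,Y\}$, with monomers allowed on row $0$. Let $Z$ be the partition function. Define a matrix $\K$ whose columns are $V$ and the points $(x,-1)$, and whose rows are $V$ and new points $o_x$, $x\in\Z/2n\Z$:
\begin{align}
(\K f)(x,y)&=f(x,y-1)-f(x,y+1)+(-1)^y[f(x-1,y)-f(x+1,y)],\label{K1}\\
(\K f)(o_x)&=f(x+1,-1)-f(x,-1)-z^2[f(x,0)+f(x+1,0)].\label{K2}
\end{align}
Here $f(\cdot,Y+1)=0$. The nonzero entries define a weighted bipartite graph $V^\sharp$. It contains two copies of $V$. \textbf{Sheet 1} has the white rows and black columns, and \textbf{sheet 2} has the black rows and white columns. Call the columns $(x,0)$ and $(x,-1)$ the \textbf{cell} at $x$. Given a dimer cover, put $\chi(x+\frac12)=\frac12$ if $o_x$ is matched in the cell at $x+1$, and $-\frac12$ otherwise.

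\begin{prop}\label{unfold}
The dimer model on $V^\sharp$ can be sampled as follows. Take two independent free boundary configurations. Exchange the matchings along some of the arcs so that $H$ takes alternately the values $\pm\frac12$ on the boundary, choosing fairly between the two ways to do so. The results are the configurations on the two sheets, and the boundary values are $\chi$. The partition function is $2Z^2$. The same holds with any edge weights common to both sheets.
\end{prop}

\begin{proof}
Let $a=1$ if the column $(x,0)$ is unmatched within its sheet, and $a=0$ otherwise. Define $b$ likewise for the row $(x,0)$. The cell at $x$ is matched to $a+1-b$ of the points $o_{x-1},o_x$. Hence $\chi(x+\frac12)-\chi(x-\frac12)=b-a$, which is the increment of $H$.

For $(a,b)=(0,0),(1,1),(1,0),(0,1)$ the cell has weight $1,z^2,2z^2,1$ respectively. The last two cases are the ends of arcs, and they alternate along the boundary. So the total weight is $z^{\#\rm monomers}2^{\#\rm arcs}$.

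Each arc encloses an even number of other ends. Given $\chi$, it therefore admits exactly one of its two assignments to $M_1,M_2$, while each loop admits both. Summing over the two choices of $\chi$ gives twice the weight of the superposition under two independent copies.
\end{proof}

We call the resulting height function $\widehat H$ the \textbf{alternating height function}. It is centred, by the symmetry that exchanges the two sheets. Let $\eta_0=\pm\frac12$ be the function that extends $\chi$ and changes sign exactly across arcs. For a loop $\ell$, let $\1_\ell$ indicate the side not containing row $0$. Then
\begin{equation}\label{series}
\widehat H=\eta_0+\sum_\ell\sigma_\ell\1_\ell,\qquad H=\text{const}+\sum_\alpha\sigma_\alpha\1_\alpha+\sum_\ell\sigma_\ell\1_\ell .
\end{equation}
Given the strands and $\chi$, all the signs $\sigma$ are independent and fair.

Draw sheet 2 upside down below sheet 1. Then $V^\sharp$ lies on a cylinder and its faces are quadrilaterals. By inspection, the product of the entries of $\K$ around each face is negative. So $\K$ is a Kasteleyn matrix with either periodic or antiperiodic conditions in $x$. The periodic matrix is singular: it kills the indicator of the odd rows if $Y$ is odd, and $(-1)^x$ times the indicator of the even rows if $Y$ is even. We therefore use the antiperiodic one.

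\subsection{The inverse Kasteleyn matrix}

Let $\gamma_u=1$ on even rows and $\gamma_u=i$ on odd rows. For $k\in(0,\pi)$ put
\[
\eps=\eps(k)=\operatorname{arsinh}(\sin k),\qquad f_k(u)=\gamma_ue^{ikx-\eps y},\qquad r(k)=\frac{e^{-\eps}-z^2\cot(k/2)}{e^{\eps}+z^2\cot(k/2)},
\]
where $u=(x,y)$. Let $\Ck^{\rm pl}$ be the antisymmetric inverse of \eqref{K1} on $\Z^2$ that vanishes at infinity. It is zero between vertices of equal colour. Between vertices of opposite colours it has the classical expansion
\begin{equation}\label{plane}
\Ck^{\rm pl}(u,v)=-\frac1\pi\Re\frac{\gamma_u\gamma_v}{u-v}+O(|u-v|^{-3}).
\end{equation}

\begin{lemma}\label{kernel}
As $Y\to\infty$ and then $n\to\infty$, the matrix $\K^{-1}$ converges. On $\G\times\G$ the limit is $\Ck=\Ck^{\rm pl}+R$, where
\begin{equation}\label{R}
R(u,v)=-\frac1{2\pi}\Im\int_0^\pi r(k)f_k(u)\overline{f_k(v)}\,\frac{dk}{\cosh\eps},\qquad |\Ck(u,v)|\le\frac C{1+|u-v|}.
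\end{equation}
For distinct points, $\E\prod_j\chi(x_j+\frac12)$ converges to $\det[g^z(x_i-x_j)]$, where
\begin{equation}\label{gz}
g^z(X)=\frac1{2\pi}\int_0^\pi\sin(kX)\,\frac{e^\eps\cos(k/2)-z^2\sin(k/2)}{e^\eps\sin(k/2)+z^2\cos(k/2)}\,dk .
\end{equation}
\end{lemma}

\begin{proof}
The antiperiodic momenta avoid $0$ and $\pi$, and negative momenta give complex conjugates. Substituting $f=\gamma\,p(y)e^{ikx}$ turns the homogeneous equations \eqref{K1} and \eqref{K2} into
\begin{equation}\label{rec}
p(y-1)=2\sin k\;p(y)+p(y+1),\qquad p(-1)=-z^2\cot(k/2)\,p(0).
\end{equation}
The decaying solution of the first equation is $e^{-\eps y}$. The solution of both equations is $(-1)^ye^{\eps y}+re^{-\eps y}$. Gluing these at the source gives the limit $Y\to\infty$ of the Green's function for each $k$. The sum over $k$ is a Riemann sum of a bounded function. The terms containing $r$ give $R$, and the others give $\Ck^{\rm pl}$.

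We have $|r|\le1$, and $r$ has total variation at most $C$ because $\cot(k/2)$ is monotone. Bounding the integral directly, or after one integration by parts, gives the estimate in \eqref{R}.

By Kasteleyn's theory, the events $\{\chi(x+\frac12)=\frac12\}$ are determinantal. The kernel at $(x,x')$ is $f(x+1,-1)-z^2f(x+1,0)$, where $f=\K^{-1}(\cdot,o_{x'})$. In Fourier space $f$ is the multiple of $f_k$ for which \eqref{K2} equals one. The symbol of the kernel is therefore
\[
\frac{e^{ik/2}(z^2-ie^\eps)}{2\big(e^\eps\sin(k/2)+z^2\cos(k/2)\big)} .
\]
Its real part is $\frac12$, so the kernel is $\frac12\1_{x=x'}+g^z(x-x')$.
\end{proof}

\subsection{Infinite volume limit}

Let $\omega$ be a set of disjoint edges covering a finite set $X$. By Proposition~\ref{unfold} applied to doubled edges, the limiting probability that one copy contains $\omega$ is $|\det\Ck_X|^{1/2}$, where $\Ck_X$ is the restriction to $X\times X$. We check that
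\begin{equation}\label{prob}
\mu_z(\omega)^2=|\det\Ck_X| .
\end{equation}
This holds with the coupling function of \cite{BLQ} in place of $\Ck$. Undo their gauge change, and let $f(x,-1)$ be $z$ times the sum of the values at the two triangle vertices below $(x,0)$. Their equations then become \eqref{K1} and \eqref{K2}. Their coupling function vanishes at infinity, by \cite[Proposition 3.4 and Corollary 3.9]{BLQ}.

Let $f$ be the difference of the two inverses, with the source fixed. Eliminating the odd rows shows that $(-1)^xf$ is harmonic on the even rows, for the network with conductance $1$ on steps of length two and $z^2$ on unit steps along row $0$. It vanishes at infinity, so it is zero. Then \eqref{K1} makes each odd row $2$-periodic, hence zero. This proves \eqref{prob}.

The formulas for $\Ck$ also make sense for $z=0$. They give the inverse Kasteleyn matrix of the Temperleyan half-plane measure $\mu_0$.

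From now on $\P$ is the law on a cylinder that depends on $\delta$. We take it so large that, in the rescaled window $\{|u|\le1/\delta\}$, both the two copies and the doubled model are within $e^{-1/\delta}$ of their infinite volume laws in total variation. We identify the complement of the window with $\infty$. The only property of its radius that matters is that it diverges.

\section{Scaling limit of the height functions}\label{S3}

\subsection{Cumulants}

For $\nu=\pm$ write $w^+=w$ and $w^-=\bar w$. Let $\Theta$ be a smooth compactly supported vector field. By the divergence theorem on each face,
\[
-(h,\operatorname{div}\Theta)=\sum_e\theta(e)\1_{e\in M}+\text{const},
\]
where $\theta(e)$ is $s(e)\int_e\Theta_1$ for a vertical edge and $-s(e)\int_e\Theta_2$ for a horizontal edge. Every test function of mean zero has the form $\operatorname{div}\Theta$.

\begin{lemma}\label{vertex}
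Let $F$ be smooth. Sum over the edges $e$ of one sheet, with column $u$ and row $v$. Then
\[
\sum_e\theta(e)\K(v,u)\gamma_u^\nu\gamma_v^{\nu'}F(u,v)=\pm\frac{\1_{\nu=\nu'}}\delta\int\nu i\,(\Theta_1+\nu i\Theta_2)(u)\,F(u,u)\,du+O(\delta),
\]
with the sign $+$ for sheet 1 and $-$ for sheet 2.
\end{lemma}

\begin{proof}
Consider sheet 1, and let $(x,y)$ be the lower or left endpoint of $e$. On vertical edges $s(e)\K(v,u)=1$ and $\gamma_u\gamma_v=i$. On horizontal edges $s(e)\K(v,u)=(-1)^y=\gamma_u\gamma_v$. For $\nu=\nu'$ this gives the stated constant factors. For $\nu\ne\nu'$ the factor is proportional to $(-1)^x$ on vertical edges and to $(-1)^y$ on horizontal ones.

Now expand around the midpoint of $e$. The first order term carries an extra factor $(-1)^{x+y}$, so it oscillates in every case. Oscillating sums of smooth functions, and the errors of smooth Riemann sums, are smaller than any power of $\delta$. The remainder is $O(\delta^3)$ per edge. On sheet 2 the sign of $s(e)\K(v,u)$ is reversed.
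\end{proof}

We need the scaling limit of $R$. For $\Im\zeta>0$ put
\[
b(\zeta)=-i\int_0^\infty\frac m{k+m}e^{ik\zeta}dk,\qquad a(\zeta)=\frac1\zeta-b(\zeta).
\]
Only $k$ and $\pi-k$ of order $\delta$ contribute to \eqref{R}. If $z\le1$, then $r(\delta k)\to\frac{k-m}{k+m}$ and $r(\pi-\delta k)\to1$. If $z\ge1$, these limits are $-1$ and $\frac{m-k}{m+k}$. Hence, uniformly on compact subsets of $\H^2$,
\begin{equation}\label{Rlim}
R(u,v)=\frac\delta\pi\Re\big[\gamma_u\bar\gamma_v\,\varrho(u-\bar v)\big]+o(\delta).
\end{equation}
Here $\varrho=b$ for equal colours. For opposite colours, $\varrho=-a$ if $z\le1$ and $\varrho=a$ if $z>1$. We pass to a subsequence along which one of these two cases holds.

Let $h_1',h_2'$ be the centred height functions of the two sheets. Then $\widehat H=h_1'-h_2'$ modulo constants, and $h_1'+h_2'=h_1+h_2$.

\begin{prop}\label{cum}
The joint cumulants of order $n$ of the variables $(h_\iota',f)$, with $f$ of mean zero, converge to limits bounded by $C^nn!$. Suppose one test function is $\Delta\varphi$ with $\varphi\in C_c^\infty(\H)$. Then the limit is zero if $n\ge3$. If $n=2$, it is the same as for two independent dimer models in the full plane. The variance of $(h,f)$ converges to \eqref{var}.
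\end{prop}

\begin{proof}
Let $n\ge3$. By the determinantal formula and \eqref{R}, terms with repeated edges contribute $O(\delta\log(1/\delta))$. The cumulant is then
\[
(-1)^{n-1}\sum_\pi\sum_{e_1,\dots,e_n}\prod_j\theta_j(e_j)\K(v_j,u_j)\Ck(u_j,v_{\pi(j)})+o(1),
\]
where $\pi$ ranges over cyclic permutations. The sum is dominated by $\int\prod_j|u_j-u_{\pi(j)}|^{-1}\le C^n$, so we may discard a neighbourhood of the diagonals.

Away from them, \eqref{plane} and \eqref{Rlim} give $\Ck(u,v)\approx\frac\delta{2\pi}\sum_{\nu,\nu'}\gamma_u^\nu\gamma_v^{\nu'}S^{\nu\nu'}(u,v)$. The kernel $S^{\nu\nu'}$ depends on the sheets of $u$ and $v$, and is holomorphic in $u^\nu$ and $v^{\nu'}$. Its only singularity is the pole $-1/(u-v)^\nu$, present when the signs and the sheets agree. By Lemma~\ref{vertex}, the limit is a sum over one sign $\nu_j$ and one sheet for each point, of integrals of
\[
\sum_\pi\prod_jS^{\nu_j\nu_{\pi(j)}}(u_j,u_{\pi(j)})
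\]
against $\prod_j(\Theta_{j,1}+\nu_ji\Theta_{j,2})(u_j)$.

As in \cite{K01}, the poles at $u_1=u_j$ cancel between the cycle in which $1$ comes just before $j$ and the one in which it comes just after. So the sum is holomorphic in $u_1^{\nu_1}$. If $\Theta_1=\nabla\varphi$, the integral over $u_1$ therefore vanishes.

For $n=2$, expand $\Ck=\Ck^{\rm pl}+R$. The terms without $R$ are those of the full plane model, whose covariance converges to $-\frac1{2\pi^2}\log|u-v|$ \cite{dT}. The terms with one $R$ converge as above. Their limit is zero, since $\Ck^{\rm pl}$ preserves $\nu$ and $R$ reverses it. The terms with two factors $R$ have holomorphic kernels, so they vanish against $\nabla\varphi$.

For the covariance of $\partial_xh_\iota'(u)$ and $\partial_xh_{\iota'}'(v)$, these last terms give $\frac1{2\pi^2}\Re\,a(u-\bar v)^2$ if $\iota=\iota'$, and $-\frac1{2\pi^2}\Re\,b(u-\bar v)^2$ otherwise. The covariance of $h$ is half that of $h_1'+h_2'$. Finally,
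\[
a^2-b^2=\frac1{\zeta^2}-\frac{2b}\zeta,\qquad \frac{b(\zeta)}\zeta=-\int_0^\infty m\log(1+q/m)e^{iq\zeta}dq ,
\]
and integrating twice gives \eqref{var}.
\end{proof}

The cumulants of $h$ are half those of $h_1'+h_2'$. So along our subsequence $h$ converges to $1/\sqrt2$ times a Dirichlet GFF plus an independent harmonic function.

\subsection{Boundary values}

Put $D(u)=\widehat H(u)-\chi(\Re u)$.

\begin{lemma}\label{apriori}
If $\Im u,\Im u'\le\rho$ with $\rho\ge\delta$, and $d=|\Re u-\Re u'|$, then $|\E D(u)D(u')|\le C\log(1+\rho^2/d^2)$.
\end{lemma}

\begin{proof}
By \eqref{R}, two dimer indicators at lattice distance $t$ have covariance $O((1+t)^{-2})$. Write $D(u)$ and $D(u')$ as sums of increments along paths from the boundary. If $d\ge\rho$, use vertical paths.

Otherwise suppose $\Re u\le\Re u'$. Let the first path run a distance $\rho$ to the left, then up, then right to $u$. Let the second do the mirror image. Two edges lying $t$ and $t'$ steps to the left of $\Re u$ and to the right of $\Re u'$ are at lattice distance at least $d/\delta+t+t'$. Summing gives $C(1+\log(\rho/d))$.
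\end{proof}

\begin{prop}\label{field}
The pair $(\widehat H,\chi)$ is tight, with the weak-$*$ topology for $\chi$. In any subsequential limit $(\Gamma,\chi)$, the process $\chi$ is as in Theorem~\ref{T2}(1), and $\Gamma^0=\Gamma-\mathcal P\chi$ is a Dirichlet GFF.
\end{prop}

\begin{proof}
Tightness follows from Lemma~\ref{apriori}. Suppose $z\le1$. The fraction in \eqref{gz} differs from $2/(k+2z^2)$ by a function whose supremum and total variation are at most $C$. Hence $g^z(X)=g_{2z^2}(X)+O(1/|X|)$. For $z\ge1$, the change $k\mapsto\pi-k$ gives $g^z(X)=(-1)^Xg_{2z^{-2}}(X)+O(1/|X|)$. The sign $(-1)^X$ does not affect determinants.

This proves \eqref{kondo}, and the moments determine the law since $\chi$ is bounded. If $m<\infty$ then $g_m(0+)=\frac12$, so $\E\chi^2=\frac14$ and $\chi=\pm\frac12$. The cases $m=0$ and $m=\infty$ follow from the two-point function.

By Proposition~\ref{cum}, there is a Dirichlet GFF $\Gamma^0$ with $(\Gamma^0,\Delta\varphi)=(\Gamma,\Delta\varphi)$ for all $\varphi\in C_c^\infty(\H)$. So $w=\Gamma-\Gamma^0-\mathcal P\chi$ is harmonic. By Lemma~\ref{apriori} and the mean value property, $\sup_u\E w(u)^2<\infty$. Thus $w(u)$ is the Poisson integral of $w$ over any lower horizontal line.

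Average this identity smoothly over the lines at heights in $[\rho,2\rho]$, to get $w(u)=(w,f_\rho)$. The variables $(\Gamma-\chi,f_\rho)$ and $(\Gamma^0,f_\rho)$ have variance $O(\rho)$, the first by Lemma~\ref{apriori}. Also $(\mathcal P\chi-\chi,f_\rho)\to0$. Letting $\rho\to0$ gives $w=0$.
\end{proof}

\section{Crossing estimates}\label{S4}

\subsection{Estimates in the bulk}

We use two known results.

\begin{thm}[{\cite[Theorem 1.1]{OAI}}]\label{TOAI}
The loops of two independent samples of $\mu_0$ converge in law, as a collection of curves, to nested $\CLE_4$ in $\H$.
\end{thm}

The second is Schramm's theorem \cite[Section 10]{Sch} that the trunk and the dual trunk of the uniform spanning tree of $\delta\Z^2$ do not meet in the limit. We use it in this form. Fix a compact subset of an open square. As $\delta\to0$ and then $r\to0$, the probability tends to zero that some ball of radius $r$ centred in that set meets both a path of the tree and a path of the dual tree, each with both ends outside the square.

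Let $\mu_{\rm pl}$ be the full plane dimer measure. Let $\B$ be either of the two sublattices of black vertices with mesh $2\delta$, and let $\B^*$ be the other. A dimer covering a vertex of $\B$ is an \textbf{arrow} to a neighbour in $\B$. The next lemma is related to the absolute continuity of Temperleyan models proved in \cite{BL}.

\begin{lemma}\label{arrows}
Let $Q$ be a square with $4Q\subset\H$. For every choice $\omega$ of the dimers covering $\B\cap Q$, we have $\mu_z(\omega)\le C\mu_0(\omega)$ and $\mu_z(\omega)\le C\mu_{\rm pl}(\omega)$.
\end{lemma}

\begin{proof}
A cycle of arrows encloses an odd number of vertices, so we may assume that $\omega$ has none. Let $X$ be the set it covers. The matrix $\Ck$ differs from that of $\mu_0$, or of $\mu_{\rm pl}$, by a matrix $R'$ of the form \eqref{R} with $|r|\le2$. Both reference matrices are limits of the inverse Kasteleyn matrices $\mathbf C$ of Temperleyan rectangles \cite{K00}, extended antisymmetrically. By \eqref{prob} it suffices to bound $\det(\mathbf C+R')_X/\det\mathbf C_X$.

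Let $\psi$ be a smooth cutoff, equal to one on $2Q$ and supported in $3Q$. Let $a_k=\K(\psi f_k)$, so that $f_k=\mathbf Ca_k$ on $X$. Since $\K f_k=0$ in $3Q$, the vector $a_k$ is supported near $3Q\setminus2Q$ and $\|a_k\|_2^2\le Ce^{-c\eps/\delta}$. Hence $R'_X=(\mathbf C\mathbf S\mathbf C)_X$, where $\mathbf S$ is an integral of tensor products of $a_k$ and $\bar a_k$, with trace norm at most $C\delta$.

The ratio equals $\det(I+\mathbf D\mathbf S)$, where $\mathbf D=\mathbf C_{\cdot X}\mathbf C_X^{-1}\mathbf C_{X\cdot}$. This matrix is $\mathbf C$ minus the inverse for the rectangle with $X$ removed. Each $a_k$ sums to zero over $\B$ and over $\B^*$, because $\K$ kills their indicators. So it is enough to prove the following claim.

\emph{For white $w$ in the annulus $3Q\setminus2Q$, the oscillation of $\mathbf D(\cdot,w)$ over each black sublattice in this annulus is $O(\delta)$.}

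Indeed, we may then replace $\mathbf D$ by a matrix of norm at most $C/\delta$, and use $|\det(I+A)|\le e^{\|A\|_1}$.

Let $G$ be the Green's function of the walk on $\B$ in the rectangle, which is killed either at the root or on the sides. Let $w^\pm$ be the neighbours of $w$ in $\B$. On $\B$ we have $\mathbf C(\cdot,w)=\pm(G(w^+,\cdot)-G(w^-,\cdot))$.

With $X$ removed, the same formula holds off $Q$ with the Green's function $G_\omega$ of the walk that follows the arrows while in $Q$. To see this, extend the inverse by zero. Applying $\K$ gives $\1_w$ plus a function supported on the arrows. Applying $\K$ again shows that we have a potential which vanishes on $Q$, and in which the current absorbed by $Q$ is carried along the arrows and reinjected. This is the equation for $G_\omega$.

Decomposing at the first visit to $Q$ gives
\[
\mathbf D(b,w)=\sum_{v\in Q}\pi(v)\,\big(G(v,b)-G_\omega(v,b)\big),
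\]
where $\pm\pi$ is the difference of the hitting distributions from $w^\pm$. Let $p$ be the probability that the walk from $w^+$ is killed before hitting $Q$. By the Harnack and gradient estimates, $\sum|\pi|\le C\delta$ and $|\sum\pi|\le Cp\delta$.

Let $b\in\frac72Q\setminus\frac74Q$, and let $g$ be $G(\cdot,b)$ or $G_\omega(\cdot,b)$. The values of $g$ on $Q$ are averages of its values on $\partial(\frac32Q)$. From that contour, the expected number of visits to $b$ before returning to $Q$ is at most $C$. The hitting distributions of $Q$ from its points are comparable. Therefore
\[
\max_Qg\le C+(1-cp)\max_Qg,\qquad \osc_Qg\le C+(1-c)\osc_Qg+Cp\max_Qg .
\]
So $\max_Q g\le C/p$ and $\osc_Q g\le C$, which gives $|\mathbf D(b,w)|\le C\delta$ on $\B$. This function is harmonic in $b$, so its increments in the smaller annulus are $O(\delta^2)$. By \eqref{K1} they are also $O(\delta^2)$ on $\B^*$. This proves the claim.
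\end{proof}

\begin{prop}\label{bulk}
Let $K\subset\H$ be compact and $r>0$. The following events have probability tending to zero as $\delta\to0$ and then $\rho\to0$.
\begin{enumerate}
\item For some $u\in K$, four edge-disjoint pieces of strands cross $B(u,r)\setminus B(u,\rho)$.
\item For a given $u\in K$, no loop in $B(u,r)\setminus B(u,\rho)$ surrounds $u$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\mu_0$ this follows from Theorem~\ref{TOAI}, since the loops of $\CLE_4$ are simple and disjoint, and infinitely many surround a given point. Both events grow as $r$ decreases, so we may take $r$ small. We may also assume $K\subset\frac12Q$.

Each white vertex is the midpoint of one edge of $\B$ and one of $\B^*$. Call open the one that contains its partner. The arrows of $\B\cap Q$ determine the open edges of both lattices in $\frac34Q$. A \emph{bridge} is a simple open path in $\frac34Q$ with both ends on its boundary.

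The arrows from any vertex lead to that boundary along a simple open path. If the vertex is on no bridge, only one of its open edges leads there. Hence, in a ball that meets no bridge of $\B^*$, the dimers are determined by the arrows of $\B$.

Under $\mu_{\rm pl}$ the open edges form the uniform spanning tree and its dual. By Schramm's theorem and Lemma~\ref{arrows}, outside an event of probability $o_r(1)$, no ball $B(u,2r)$ meets bridges of both lattices, in either $M_1$ or $M_2$.

There are four ways to choose a lattice for each copy. For each choice, consider the event that (1), or (2), occurs at a point $u$ where $B(u,2r)$ meets no bridge of the two opposite lattices. It is determined by the chosen arrows. By Lemma~\ref{arrows}, its probability is at most $C$ times that of (1), or (2), under $\mu_0\otimes\mu_0$. Now let $\delta$, $\rho$ and $r$ tend to zero in this order.
\end{proof}

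\subsection{Estimates at the boundary}

In this subsection we use lattice units. Let $N(w,y)$ be the number of pieces of strands that join the two vertical sides of $[0,w]\times[0,y)$ inside this rectangle, and touch those sides only at their ends.

\begin{prop}\label{bdry}
Under $\mu_z\otimes\mu_z$, uniformly in $z$:
\begin{enumerate}
\item $\log\E\,2^{N(w,y)}\le C(1+y/w)$ whenever $w$ is a power of $3$;
\item $\P(N(w,y)\ge1)\to0$ as $y\to\infty$ and $w/y\to\infty$.
\end{enumerate}
\end{prop}

The idea of cutting strands and reassigning the pieces, so as to create a flux that the transfer matrix penalises, appears in \cite{OAI}. A free boundary absorbs flux, so their conserved particle number is not available here. We use an exponential tilt instead.

\begin{proof}
\emph{Step 1: cost of a tilt.} Let $0<\theta\le\frac12$. Let $Z_\theta$ be the partition function on the cylinder when each horizontal edge $e$ in the rows $0,\dots,y-1$ has weight $e^{\theta s(e)}$. We claim that
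\begin{equation}\label{tilt}
\lim_n\lim_Y\frac1n\log\frac{Z_\theta}Z\le C(\theta^2y+\theta/y).
\end{equation}
By Proposition~\ref{unfold}, $2Z_\theta^2$ is a determinant. Treat black and white columns separately, with momenta $k\in(0,\pi)$. In the tilted rows, $\sin k$ in \eqref{rec} becomes $\sin(k+i\theta)$ for black columns, and its conjugate for white columns. Let $p$ be the black solution with $p(j)=e^{-\eps(j-y+1)}$ for $j\ge y-1$.

Eliminate the rows from the top. As $Y\to\infty$, the determinant of the block with momentum $k$ is, up to a factor independent of $\theta$,
\[
|p(-1)|^2+\frac{2z^2}{\sin k}\Re\big(p(-1)\overline{p(0)}\big)+z^4|p(0)|^2 .
\]
This is at most
\[
\big(|p(-1)|+z^2\cot\tfrac k2\,|p(0)|\big)\big(|p(-1)|+z^2\tan\tfrac k2\,|p(0)|\big),
\]
with equality at $\theta=0$. With $E=\eps(k+i\theta)$ we have
\[
p(y-1-j)=Ae^{Ej}+(1-A)(-e^{-E})^j,\qquad A=\frac{e^E+e^{-\eps}}{2\cosh E}.
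\]
Both $E-\eps$ and $A-1$ are purely imaginary to first order in $\theta$. So the tilt multiplies $|p(-1)|$ and $|p(0)|$ by at most $e^{C\theta^2y}(1+C\theta e^{-2\eps(y-1)})$. Integrating the logarithm over $k$ proves \eqref{tilt}.

\emph{Step 2: cutting.} Split a rectangle of height $y$ into a left zone of width $w$, a gap of width $w'$, and a right zone of width $w$. Let $N,N_L,N_R$ count the crossings of the whole rectangle and of the two zones. We show that
\begin{equation}\label{cut}
\E\big[2^{-N_L-N_R}\cosh(\theta w')^N\big]\le\exp\big(C(\theta y+\theta w'/y+\theta^2yw')\big).
\end{equation}

Given the superposition, mark the edge next to the gap on each crossing of a zone. Cut the strands at the midpoints of the marked edges. Assign each resulting piece to $M_1,M_2$ alternately, in either of the two ways, and give each mark the weight $\frac12$. In the gap, apply the tilt $\theta$ to $M_1$ and $-\theta$ to $M_2$. Let $Z^{\rm cut}$ be the total weight.

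A piece with net horizontal displacement $d$ in the tilted region contributes $2\cosh(\theta d)$. There are at least as many pieces as strands. Each crossing of the whole rectangle contains exactly two marks, and the piece between them has $|d|=w'$. So $Z^{\rm cut}/Z^2$ is at least the left side of \eqref{cut}.

For the upper bound, let $T$ be the transfer matrix across one column. It is symmetric, is indexed by the sets of horizontal dimers on the two sides, and satisfies $Z=\tr T^{2n}$. Let $U$ be the diagonal matrix of the tilt on one layer of horizontal edges. The next layer carries $U^{-1}$. Hence $X=U^{1/2}TU^{-1/2}$ has Schatten norm $\|X\|_{2n}^{2n}=Z_\theta$.

Let $W$ be the transfer matrix of both copies across a zone, including the cuts. Take $n$ divisible by $w+1$, and put $q=2n/(w+1)$. Then $\|W\|_q^q=\tr(WW^T)^{q/2}$ is the weight of a cylinder tiled by reflected copies of the zone, without tilt. Each mark adds at most one piece and has weight $\frac12$, so $\|W\|_q^q\le Z^2$.

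Now $Z^{\rm cut}$ is the trace of a product of the following factors:
\begin{itemize}
\item two zone matrices;
\item $w'-1$ matrices $X\otimes X^T$ or their transposes;
\item two diagonal matrices of operator norm at most $e^{\theta y}$;
\item copies of $T\otimes T$.
\end{itemize}
H\"older's inequality for Schatten norms gives $Z^{\rm cut}/Z^2\le e^{2\theta y}(Z_\theta/Z)^{(w'-1)/n}$. With \eqref{tilt} this proves \eqref{cut}.

\emph{Step 3: iteration.} Take $w'=w$ and $\theta=\beta/w$, where $\cosh\beta=2^8$ and $w\ge2\beta$. Write
\[
2^N=\big(2^{-N_L-N_R}\cosh(\beta)^N\big)^{1/8}\,(2^{N_L})^{1/8}\,(2^{N_R})^{1/8}.
\]
By H\"older's inequality, $L(w)=\log\E2^{N(w,y)}$ satisfies $L(3w)\le C(1+y/w)+\frac14L(w)$. Since $N\le y$ always and $\frac14<\frac13$, induction gives (1).

For (2), take $w\in[y,3y]$ a power of $3$, so that $N_L+N_R$ is tight. Take $\theta=c/y$ with $c$ small. For large $y$, \eqref{cut} gives $\P(N\ge1,\,N_L+N_R\le K)\le C2^Ke^{-cw'/2y}$.
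\end{proof}

\begin{cor}\label{tight}
The collections of arcs and loops are tight. Almost surely, every subsequential limit has the following properties.
\begin{enumerate}
\item[(a)] Inside $\H$, the curves are simple and mutually disjoint.
\item[(b)] No curve has a nonconstant piece contained in $\partial\H$.
\item[(c)] A given point of $\H$ is surrounded by arbitrarily small loops.
\end{enumerate}
\end{cor}

\begin{proof}
A piece of strand of spherical diameter at least $r$ crosses one of finitely many annuli in $\H$, or one of finitely many rectangles as in Proposition~\ref{bdry}. If many pieces cross an annulus, two of them come close on its middle circle. So by Propositions~\ref{bulk}(1) and \ref{bdry}(1), the number of disjoint pieces of diameter at least $r$ is tight for each $r$. This implies tightness of the curves \cite{AB}. Properties (a), (b) and (c) follow from Propositions~\ref{bulk}(1), \ref{bdry}(2) and \ref{bulk}(2) respectively.
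\end{proof}

\section{The Markov property in the limit}\label{S5}

Call a variable \textbf{exterior} to an open set $U\subset\H$ if it is a function of $\chi$ and of the dimers on edges not contained in $U$. We must show that microscopic exterior information does not bias the field in $U$.

\begin{lemma}\label{ward}
Consider one copy of the model. Let $V$ be a disc with closure in $\H$, and let $\varphi\in C_c^\infty(V)$. If $\Xi$ is exterior to $V$ and $|\Xi|\le1$, then $\cov(\Xi,(h,\Delta\varphi))=O(\delta)$.
\end{lemma}

\begin{proof}
We first bound the weight $Z(b,w)$ of configurations with holes at two vertices $b,w$, by reflection positivity as in \cite{LT}. Let $T_*$ be the transfer matrix of a column with some vertices removed. Then $T_*^2\le T^2$ entrywise, since adjacent holes can be filled with horizontal dimers. Hence $\|T_*\|_{2n}\le\|T\|_{2n}$, and H\"older's inequality gives $Z(b,w)\le Z$.

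Given the exterior configuration $\xi$, the dimers in $V$ are uniform on a subgraph whose Kasteleyn matrix $\K_\xi$ is a restriction of $\K$. By Cramer's rule, $|\K_\xi^{-1}(b,w)|$ is at most the ratio of the numbers of covers with and without the holes. So $\E|\K_\xi^{-1}(b,w)|\le1$. The function
\[
J(b,w)=\cov\big(\Xi,\K_\xi^{-1}(b,w)\big)
\]
is thus bounded by $2$. Away from $\partial V$ it is killed by $\K$ in each variable.

Multiply $J$ by a smooth cutoff in each variable, apply $\K$ in both, and invert with $\Ck^{\rm pl}$. Near the support of $\varphi$ this gives
\[
J(b,w)=\sum_{w',b'}\Ck^{\rm pl}(b,w')\,S(w',b')\,\Ck^{\rm pl}(b',w).
\]
Here $S=O(\delta^2)$, and $w',b'$ stay a fixed distance from that support. By \eqref{plane},
\[
J(b,w)=\sum_{\nu,\nu'}\gamma_b^\nu\gamma_w^{\nu'}F^{\nu\nu'}(b,w)+O(\delta^2),
\]
where $F^{\nu\nu'}$ is bounded and holomorphic in $b^\nu$ and $w^{\nu'}$.

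The covariance we want is $-\sum_e\theta(e)\K(w,b)J(b,w)$, with $\Theta=\nabla\varphi$. The error $O(\delta^2)$ contributes $O(\delta)$. In Lemma~\ref{vertex} the main terms vanish, because $\partial_x\varphi+\nu i\partial_y\varphi$ integrates to zero against functions holomorphic in $u^\nu$.
\end{proof}

\begin{prop}\label{markov}
Let $\Xi_\delta$ be exterior to $U$ in the doubled model, and suppose $(\Xi_\delta,\widehat H,\chi)$ converges in law to $(\Xi,\Gamma,\chi)$. Then the projection of $\Gamma^0$ on $H_0^1(U)$ is independent of $\Xi$, $\chi$ and the orthogonal projection. In particular, $\Gamma^0$ is independent of $\chi$.
\end{prop}

\begin{proof}
\emph{One copy in a disc.} Let $V$ be as in Lemma~\ref{ward}. Take a joint subsequential limit of $h$ and of bounded variables exterior to $V$, and call the limit of the latter $\Xi'$. The limits $X_\varphi$ of $(h,\Delta\varphi)$ extend to a Gaussian process indexed by $H_0^1(V)$, by Proposition~\ref{cum}.

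Let $V_t$ be concentric discs that shrink continuously from $V$ to its centre. Fix $\varphi$. Let $\varphi_t$ be its projection on the functions harmonic in $V_t$, and let $M_t=X_{\varphi_t}$. This is a continuous Gaussian process with independent increments, running from $0$ to $X_\varphi$.

For $s\le t$, the variable $M_s$ is an $L^2$ limit of variables arising from ones exterior to $V_t$. For $t'>t$ we have $\varphi_{t'}-\varphi_t\in H_0^1(V_t)$. So Lemma~\ref{ward} shows that $M$ is a martingale in its filtration enlarged by $\Xi'$. Its quadratic variation is deterministic, so by L\'evy's theorem $X_\varphi$ is independent of $\Xi'$.

Since the exterior variables were arbitrary, the conditional characteristic function of $(h,\Delta\varphi)$ given the exterior converges in probability to the Gaussian one.

\emph{The doubled model in a disc.} The conditional law in $V$ is the same function of the dimers along $\partial V$ for two independent copies as for the doubled model. If $k$ arcs come near $V$, independent signs agree with the alternating ones on these arcs with probability $2^{-k}$. By Corollary~\ref{tight}, $k$ is tight. So the convergence in probability also holds in the doubled model. This proves the proposition when $U$ is such a disc.

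\emph{General $U$.} Now let $X_\varphi=(\Gamma^0,\Delta\varphi)$ for $\varphi\in H_0^1(\H)$. Let $F$ be a bounded function of $(\Xi,\chi)$. If $\varphi$ is supported in a small disc in $U$, the previous step gives
\[
\E[FX_\varphi e^{iX_\psi}]=i\cov(X_\varphi,X_\psi)\,\E[Fe^{iX_\psi}]\qquad\text{for all }\psi .
\]
This is linear in $\varphi$, so a partition of unity extends it to $H_0^1(U)$. For $\psi\perp H_0^1(U)$ it is a differential equation for $t\mapsto\E[Fe^{iX_{\psi+t\varphi}}]$. Its solution is $\E[Fe^{iX_\psi}]\,e^{-t^2\var(X_\varphi)/2}$.
\end{proof}

We record the usual consequence, as in \cite[Section 4.3]{SS}. Let $Z_\delta$ be a random closed set containing the boundary, carrying some data $I_\delta$. Suppose that for each open $U$, the event $\{Z_\delta\cap U=\emptyset\}$, and $I_\delta$ on that event, are exterior to $U$.

Let $(Z,I)$ be a joint subsequential limit, and let $S_n\downarrow Z$ be closed dyadic neighbourhoods. Apply Proposition~\ref{markov} on each event $\{S_n=S\}$ and let $n\to\infty$. This shows that $Z$ is a local set of $\Gamma$, with
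\begin{equation}\label{FZ}
\F_Z=\bigcap_n\sigma\big(\chi,\,I,\,(S_k)_k,\,\Gamma|_{S_n}\big).
\end{equation}

\section{Convergence of the arcs and loops}\label{S6}

\subsection{Two lemmas on local sets}

Following \cite{ASW}, a thin local set with bounded harmonic function is called a BTLS. We use these facts about a Dirichlet GFF in a simply connected domain.
\begin{itemize}
\item A BTLS with values $\pm1$ is the $\CLE_4$ carpet of the field, and one with values $\pm\frac12$ is its ALE. The union of two conditionally independent BTLS is a BTLS \cite{ASW}.
\item If $A,A'$ are conditionally independent local sets, then $\hh_{A\cup A'}-\hh_{A'}$ tends to zero at the points of $A'\setminus A$ \cite[Lemma 3.11]{SS}.
\item Giving the ALE arcs independent jumps, as in the definition of $\Lambda_\infty$, produces a Neumann GFF \cite[Theorem 1]{QW}.
\end{itemize}

Our boundary data are rough, and our sets may touch the boundary in a large set. The following maximum principle handles both difficulties.

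\begin{lemma}\label{max}
Let $Z$ be a local set of a Dirichlet GFF in a simply connected domain $O$, and let $v\le0$ be harmonic in $O$. Suppose that almost surely $\limsup_{y\to q}(\hh_Z+v)(y)\le0$ for every $q\in Z\cap O$. Then $\hh_Z+v\le0$.
\end{lemma}

\begin{proof}
Let $O$ be the unit disc. The function $w=(\hh_Z+v)_+$, extended by zero on $Z\cap O$, is continuous and subharmonic. Also $w\le|\hh_Z|$.

\emph{First, $\sup_y\E w(y)^2\le C$.} By conformal invariance it is enough to consider $y=0$. Let $X$ be the supremum, over $|y|\le\frac12$ and $\rho\le\frac14$, of the absolute value of the circle average at $y$ with radius $\rho$, divided by $\log(1/\rho)$. It is finite \cite{HMP}, hence square integrable by Borell's inequality. Put $\bar X=\E[X|\F_Z]$. Then $|\hh_Z(y)|\le\bar X\log(1/\rho)$ whenever $\operatorname{dist}(y,Z)>\rho$.

Let $y_*$ maximise $(\frac12-|y|)w(y)$, and assume the maximum is positive. Put $t=\frac12(\frac12-|y_*|)$. On $B(y_*,t)$ we have $w\le2w(y_*)$. Since $Z$ is connected to $\partial O$, Beurling's estimate forces $\operatorname{dist}(y_*,Z)>ct$. Hence $w(0)\le4t\,w(y_*)\le4t\bar X\log(1/ct)\le C\bar X$.

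\emph{Second, $w$ is small where $Z$ is far.} Let $T(y)$ be the difference of the covariances of the GFF in $O$ and in $O\setminus Z$, evaluated at $(y,y)$. Conditioning the exponential of a small circle average on $\F_Z$ gives
\[
\E\big[e^{\theta\hh_Z(y)-\theta^2T(y)/2};\,y\notin Z\big]\le1\qquad\text{for all }\theta\in\R.
\]
So $\E[w(y);\,T(y)\le\kappa]\le C\sqrt\kappa$.

\emph{Conclusion.} Let $B$ be an independent Brownian motion from $x$. Let $\tau$ be its hitting time of $Z$, let $\tau_O$ be its exit time from $O$, and let $t_j$ be its hitting time of $\{|y|=1-2^{-j}\}$. Then $\E w(x)\le\E[w(B_{t_j});\,t_j<\tau]$.

If $T(y)>\kappa$, Brownian motion from $y$ hits $Z$ before $\tau_O$ with probability at least $c(\kappa)>0$, again by Beurling's estimate. Thus
\[
\P\big(t_j<\tau,\ T(B_{t_j})>\kappa\big)\le c(\kappa)^{-1}\,\P(t_j<\tau<\tau_O)\xrightarrow[j\to\infty]{}0 .
\]
By the two bounds above and Cauchy--Schwarz, $\E w(x)\le C\sqrt\kappa$ for every $\kappa>0$.
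\end{proof}

\begin{lemma}\label{unique}
Let $u$ be harmonic with $|u|\le\frac12$. Let $A,A'$ be thin local sets of a Dirichlet GFF, conditionally independent given the field. If $\hh_A+u$ and $\hh_{A'}+u$ take values in $\{\pm\frac12\}$, then $A=A'$.
\end{lemma}

\begin{proof}
Both sets are BTLS, so their union is one too. Condition on $\F_A$, and let $O$ be a component of the complement of $A$ on which $\hh_A+u=\frac12$.

The set $A'\cap O$ is local for the GFF in $O$, with harmonic function $\hh_{A\cup A'}-\hh_A$. At the points of $A'\cap O$ its upper limit is that of $\hh_{A'}+u-\frac12$, which is nonpositive. By Lemma~\ref{max} it is nonpositive throughout $O$. By thinness it has conditional mean zero, so it vanishes.

Comparing variances, the Green's functions of $O$ and $O\setminus A'$ agree. As $A'$ is connected to the boundary, $A'\cap O=\emptyset$. The components with value $-\frac12$ are treated in the same way. So $A'\subset A$, and equality follows by symmetry.
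\end{proof}

\subsection{Identification of the traces}

The \textbf{generation} of a loop is one plus the number of loops surrounding it. Take a joint subsequential limit of $(\widehat H,H,\chi,\eta_0)$ and of the strands, with their types, signs, generations and indicator functions. We may add countably many further tight variables to this list, and we may assume that the convergence is almost sure.

By \eqref{series} and Lemma~\ref{apriori}, the expected number of loops surrounding both $u$ and $u'$ is bounded by a locally integrable function of $(u,u')$. So the loops of diameter less than $r$ contribute $o_r(1)$ to the variance of $(\widehat H,f)$, uniformly in $\delta$. The first identity in \eqref{series} therefore holds for $\Gamma$, with convergence in $L^2$ and conditionally independent fair signs. The second also passes to the limit, since only finitely many arcs meet a compact set.

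Let $Z_0$ be the union of $\partial\H$ and the limit arcs. For $j\ge1$, let $Z_j$ be the complement of the regions inside the loops of generation $j$. Let $\eta_j=\eta_0+\sum\sigma_\ell\1_\ell$, summing over generations at most $j$.

By \eqref{FZ}, $Z_j$ is a local set. Its $\sigma$-field $\F_j$ contains $\chi$, the arcs, and the signed loops of generation at most $j$. By Corollary~\ref{tight}(c), $Z_j$ has zero area.

\begin{prop}\label{traces}
The set $Z_j$ is thin, and its harmonic function is $\eta_j$.
\end{prop}

\begin{proof}
\emph{Behaviour near $Z_j\cap\H$.} Let $V$ be a rational disc in $\H$, and let $\rho>0$ be rational and less than its distance from $\partial\H$. Consider the discrete event that no loop of generation above $j$ both comes within distance $\rho$ of $\partial\H$ and meets or surrounds $V$. Add its indicator to our list, and call the limiting event $E$.

By Corollary~\ref{tight}(a), a loop of generation above $j$ neither passes through nor surrounds a point of $Z_j\cap\H$. Hence every such point lies in some $V$ for which $E$ holds for some $\rho$. Almost surely, $\P(E|\F_j)>0$ on $E$.

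The loops that avoid the connected set $S_n$ of \eqref{FZ} do not affect $\Gamma|_{S_n}$. Their signs remain fair given $\F_j$ and $E$. As $n\to\infty$, the only other loops of generation above $j$ are those that touch $\partial\H$, and on $E$ these do not affect $V$. Therefore
\[
\E[\1_E(\Gamma-\eta_j)\,|\,\F_j]=0\quad\text{on }V.
\]

On $V$, write $\Gamma-\Gamma_{Z_j}$ as a Dirichlet GFF in $V\setminus Z_j$ plus a Gaussian harmonic function $W$. The discrete event is exterior to $V\setminus S_n$, because it can be decided by following loops from near $\partial\H$ until they enter $V$. So by Proposition~\ref{markov}, the first summand is conditionally independent of $E$. We obtain
\[
\P(E|\F_j)\,(\Gamma_{Z_j}-\eta_j)=-\E[\1_EW\,|\,\F_j]\quad\text{on }V.
\]
By Beurling's estimate, the conditional variance of $W(y)$ tends to zero as $y\to Z_j$, locally uniformly in $V$. Thus near each point of $Z_j\cap\H$, the distribution $\Gamma_{Z_j}-\eta_j$ is a function that tends to zero on $Z_j$. In particular $Z_j$ is thin.

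\emph{The harmonic function.} Let $j=0$ and condition on $\chi$. Apply Lemma~\ref{max} to $\pm\Gamma^0$, with $v=\pm\mathcal P\chi-\frac12$. This shows that the harmonic function $\hh_{Z_0}$ of $\Gamma$ satisfies $|\hh_{Z_0}|\le\frac12$. By the symmetry of the loop signs, its conditional mean given the arcs and $\eta_0$ is $\eta_0=\pm\frac12$. These are the extreme values, so $\hh_{Z_0}=\eta_0$.

For $j\ge1$, argue by induction in each component of $\H\setminus Z_{j-1}$. Lemma~\ref{max} gives $|\hh_{Z_j}-\eta_{j-1}|\le1$. The conditional mean of this difference is $\eta_j-\eta_{j-1}=\pm1$. Hence $\hh_{Z_j}=\eta_j$.
\end{proof}

By Lemma~\ref{unique}, $Z_0$ is a function of $(\chi,\Gamma^0)$, and the same function for every subsequence. With Propositions~\ref{field} and \ref{markov}, this proves Theorem~\ref{T2}(1) and (2), with $A_m=Z_0$. In each component of $\H\setminus Z_{j-1}$, the set $Z_j$ is the $\CLE_4$ carpet of the field there.

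\subsection{From traces to curves}

Near a point of $\H$, a limit curve is a simple arc whose two sides have different values of its indicator, by Corollary~\ref{tight}(a). So a limit loop that meets $\H$ surrounds an open set, and therefore contains a $\CLE_4$ loop. By (a) it equals that loop, traversed once. By (b), every nonconstant limit loop meets $\H$. So the limit loops are exactly $\mathcal L_m$.

In the same way, each excursion of a limit arc away from $\partial\H$ is one component of $A_m\cap\H$, traversed once. Each component occurs exactly once. In view of (b), only the following remains.

\begin{prop}\label{one}
Every limit arc has at most one excursion.
\end{prop}

\begin{proof}[Proof for $m=0$]
Here $\mathcal P\chi=\pm\frac12$. By Lemma~\ref{unique}, $A_0=\partial\H$, so there are no excursions.
\end{proof}

\begin{proof}[Proof for $m=\infty$]
Here $A_\infty$ is the ALE. Let $N_1(u,v)$ count the limit arcs that separate $u$ from $v$, and let $N_2(u,v)$ count the ALE arcs that do. A limit arc separates the two points exactly when an odd number of its excursions do. So $N_2-N_1$ is even and nonnegative. Let $e(u,v)$ be its expectation.

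By \eqref{var}, the limit of $H$ has the Neumann covariance. By \cite{QW}, so does the field in which the ALE arcs have independent jumps. Subtracting the variance of $(\Gamma-\eta_0,f)$ gives, for $f$ of mean zero,
\begin{equation}\label{same}
\E\sum_{\alpha\ \rm limit}(\1_\alpha,f)^2=\E\sum_{\alpha\ \rm ALE}(\1_\alpha,f)^2=\E(\eta_0,f)^2+\pi^{-2}\iint f(u)f(v)\,(G^{\rm Neu}-G^{\rm Dir})(u,v).
\end{equation}
Let $f$ be a difference of unit bumps shrinking to $u$ and $v$. The kernel $G^{\rm Neu}-G^{\rm Dir}$ is smooth, so Fatou's lemma gives $\E N_2-\P(N_2\text{ odd})\le C|u-v|^2$ locally. In particular $e(u,v)\le C|u-v|^2$.

The first equality in \eqref{same} says that $\iint f(u)f(v)e(u,v)=0$. For the same bumps, the two diagonal terms tend to zero. Hence $e=0$ almost everywhere. Any two ALE arcs both separate an open set of pairs $(u,v)$, so they belong to different limit arcs.
\end{proof}

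We now have convergence of the strands for $m=0$ and for $m=\infty$, for all admissible sequences $z(\delta)$. In both limits, no curve passes through a given boundary point.

Let $0<m<\infty$. Zooming in at a point of $\R$, by a factor that diverges slowly as $\delta\to0$, gives a sequence with $m=0$. Zooming out gives one with $m=\infty$. Hence, for every $m$,
\begin{equation}\label{null}
\text{almost surely no limit curve passes through a given point of }\partial\H .
\end{equation}
In particular, the limit arcs meet $\R$ in a set of Lebesgue measure zero.

\begin{proof}[Proof for $0<m<\infty$]
Fix a small $r$. From each end of each discrete arc, reveal the arc until it reaches spherical distance $r$ from that end. Call an arc \emph{large} if a middle part remains hidden. The number of large arcs is tight.

Add this exploration to our data. The revealed set, together with the boundary, converges to a local set $Z^r\subset Z_0$ with $\sigma$-field $\F^r\subset\F_0$. Let $O$ be the component of its complement that contains the points at distance more than $r$ from $\partial\H$. By Proposition~\ref{traces}, the harmonic function of $Z^r$ is $\hh(y)=\E[\eta_0(y)|\F^r]$ for $y\in O$.

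The corresponding discrete domains $O_\delta$ converge to $O$ in the Carath\'eodory sense. On $\partial O_\delta$, the adjacent value of $\eta_0$ changes only at the tips of large arcs. Along a further subsequence, the harmonic extensions of these values converge to an $\F^r$-measurable function $\mathfrak g$. Its boundary values are $\pm\frac12$, with a finite number $2k$ of sign changes.

Run an independent Brownian motion $B$ in $O$ until its exit time $\tau$. Almost surely $B_\tau$ is not on the limit of a hidden part. In $\H$ this follows from Corollary~\ref{tight}(a), as the tips are polar. On $\partial\H$ it follows from \eqref{null}.

So for small $\delta$ the hidden parts avoid a neighbourhood of $B_\tau$. By Beurling's estimate, the exit time from $O_\delta$ tends to $\tau$ in probability. This has two consequences.

First, $\mathfrak g(y)$ is the Brownian average of $\eta_0(B_{\tau-})$. Taking conditional expectations given $\F^r$ gives $\hh=\mathfrak g$.

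Second, if a hidden part does not meet $O$ in the limit, then the portion of $\partial O_\delta$ behind it has vanishing harmonic measure. Its two tips then contribute no sign change. Hence $k$ is at most the number of large arcs that meet $O$.

For the boundary data $\mathfrak g$, there are $k$ level lines joining the sign changes. They are disjoint simple curves that touch the boundary only at their ends, and their union is a thin local set with values $\pm\frac12$ \cite{SS,PW}. By Lemma~\ref{unique}, they form $Z_0\cap O$, which thus has exactly $k$ components.

Every large arc that meets $O$ provides at least one component, and distinct excursions provide distinct components. So no arc has two excursions meeting $O$. Letting $r\to0$ finishes the proof.
\end{proof}

\subsection{Proof of the main theorems}

By Proposition~\ref{one} and Corollary~\ref{tight}(b), the limit arcs are the closures of the components of $A_m\cap\H$. By \eqref{null} they avoid $\infty$. This proves Theorem~\ref{T2}(3).

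By \eqref{series}, the limit of $H$ is $\Lambda_m$. So all subsequential limits have the law of $(\mathcal A_m,\mathcal L_m,\Lambda_m)$. Since no limit curve passes through $\infty$, the strands that meet a given compact set stay in our window with high probability. The convergence therefore passes from the cylinders to $\mu_z\otimes\mu_z$.

Convergence holds for every sequence satisfying \eqref{m}. A diagonal argument then gives continuity in $m$, and changing the mesh gives the dilation rule.

Finally, a shift by one step exchanges the colours. So any limit $\Phi$ of $h$ has the same law as $-\Phi$. By Proposition~\ref{cum} it has exponential moments, and for small $t$,
\[
\big(\E e^{t(\Phi,f)}\big)^2=\E e^{t(\Lambda_m,f)} .
\]
This determines its law, so $h$ converges. The decomposition and the variance were obtained in Section~\ref{S3}. For $m=0$ the harmonic part has variance zero. For $m=\infty$ the field $\Lambda_\infty$ is the Neumann GFF, and hence so is $\sqrt2\,\Phi_\infty$. This proves Theorems~\ref{T1} and \ref{T3}. \qed

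\end{document}
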